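\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{IntroThm}{Theorem}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\tX}{{\widetilde{\mathcal X}}}
\newcommand{\SH}{{\mathcal{SH}}}
\newcommand{\DM}{{DM}}
\newcommand{\KGL}{{\mathrm{KGL}}}
\newcommand{\kgl}{{\mathrm{kgl}}}
\newcommand{\et}{{\text{\rm \'et}}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Char}{\operatorname{char}}
\newcommand{\im}{\operatorname{im}}
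\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}

\begin{document}

\title{Reduced norms in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the $K$-groups of a division algebra of degree $p$ in characteristic $p$ embed in the $K$-groups of its center, and we compute the image. This settles the remaining case of Merkurjev's conjecture on $SK_2$.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

Wang \cite{Wang} proved that the reduced norm $K_1(A)\to K_1(F)$ is injective when $A$ is a central simple algebra of square-free index over a field $F$. Merkurjev and Suslin \cite{MS82, Suslin} constructed a reduced norm $K_2(A)\to K_2(F)$, and Merkurjev conjectured that its kernel $SK_2(A)$ also vanishes in square-free index. Quaternion algebras were treated by Merkurjev \cite{Merk88} and Rost \cite{Rost}. The most general result I know of is due to Kahn and Levine \cite{KL}:

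\begin{IntroThm}\label{IntroThm:KL}
If the index of $A$ is square-free and prime to $\Char F$, then $SK_2(A)=0$.
\end{IntroThm}

Two questions remain.
\begin{enumerate}
\item Does the conjecture hold when $\Char F$ divides the index?
\item Is there a similar description of $K_n(A)$ for $n\ge3$?
\end{enumerate}
In general, (2) cannot even be formulated: Merkurjev \cite{Merk95} has shown that there is no reduced norm on $K_3$ compatible with field extensions. However, if $\Char F=p$ and the index is a power of $p$, reduced norms exist in every degree (proposition~\ref{prop:Nrd}). This is just the situation left open in (1), and here we answer both questions.

Let $H^{m+1}_p(F):=H^1_\et(F,\Omega^m_{\log})$ be Kato's cohomology group, so that $H^2_p(F)$ is the $p$-torsion of $\Br(F)$. By Geisser--Levine \cite{GL} we have $K_n(F)/p=K_n^M(F)/p$. A class in $H^2_p(F)$ therefore defines by cup product a map $K_n(F)\to H^{n+2}_p(F)$.

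\begin{IntroThm}\label{IntroThm:Main}
Let $F$ be a field of characteristic $p>0$, let $A$ be a central division algebra of degree $p$ over $F$, and let $X$ be its Severi--Brauer variety. Then for all $n\ge0$ the sequence
\[
0\to K_n(A)\xrightarrow{\Nrd}K_n(F)\xrightarrow{[A]\cup-}H^{n+2}_p(F)\to H^{n+2}_p(F(X))
\]
is exact. The group $K_n(A)$ has no $p$-torsion, and is generated by transfers from the finite splitting fields of $A$.
\end{IntroThm}

Together with theorem~\ref{IntroThm:KL}, this gives the conjecture in full.

\begin{IntroThm}\label{IntroThm:SK2}
$SK_2(A)=0$ for every central simple algebra $A$ of square-free index over an arbitrary field.
\end{IntroThm}

Both results are proven in section~\ref{sec:K}. One may view theorem~\ref{IntroThm:Main} as an extension to division algebras of the theorem of Geisser and Levine that $K_n(F)$ has no $p$-torsion. Such an extension is false for index $p^2$, in every degree $n\ge1$; see section~\ref{sec:Example}. Along the way we compute all the motivic cohomology of $X$ (theorem~\ref{thm:MotCoh}).

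Some parts of theorem~\ref{IntroThm:Main} were known. The case $n=0$ is Amitsur's theorem \cite[\S5.4]{GS}. For $n=1$, the injectivity is Wang's theorem, and the image was determined by Gille \cite{Gille}. For $p=2$, the kernel of the last map was computed by Aravire and Baeza \cite{AB}. Over local fields, the $p$-adic $K$-groups of division algebras were found by Hesselholt, Larsen and Lindenstrauss \cite{HLL}. For $n=2$ alone, one could think of lifting $A$ to characteristic zero. For larger $n$ there is no corresponding statement in characteristic zero, and we work in characteristic $p$ throughout.

The main step is a vanishing theorem for the motivic cohomology of the \v Cech simplicial scheme of $X$. The tools for studying this object are due to Rost and Voevodsky \cite{Voev03, Voev11}: the description of the motive of $X$ as a symmetric power, and the exactness of a Milnor operation. Away from the characteristic, they were used by Merkurjev--Suslin \cite{MS10} and Yagita \cite{Yagita} to compute its cohomology, and we follow the same outline. We obtain the one operation that we need from the slice tower of $K$-theory. The use of $K$-theory and Adams operations in place of Steenrod operations at the characteristic goes back to Haution \cite{Haution}, in the case of Chow groups. Steenrod operations in characteristic $p$ have since been constructed \cite{Primozic, AE}, but we will not need them.

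\ \\
{\bf Notation and conventions}.
From now on $F$ is a field of characteristic $p>0$. Splitting fields are not assumed to be separable. All the motivic ring spectra we use are pulled back from $\SH(\F_p)$. A smooth $F$-scheme is a filtered limit of smooth $\F_p$-schemes, so results on their cohomology proven over a perfect field apply to it by continuity.

For $Y$ smooth over $F$ of dimension $d$, the motivic cohomology $H^{a,b}(Y)$ is the higher Chow group $CH^b(Y,2b-a)$. It vanishes for $a>2b$ and for $a>b+d$. We have $H^{n,n}(F)=K^M_n(F)$, and $H^{2d+n,d+n}(Y)$ is generated by the images of the groups $K_n^M(F(y))$, for $y$ a closed point of $Y$.

\section{Reduced norms}

We will use the following results of Geisser and Levine \cite[theorem 1.1 and \S8]{GL}. The statements on Milnor $K$-theory are due to Bloch--Kato--Gabber \cite{BK} and Izhboldin \cite{Izh}.

\begin{thm}\label{thm:GL}
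Let $L$ be a field of characteristic $p$.
\begin{enumerate}
\item $H^{a,b}(L)$ is uniquely $p$-divisible for $a\ne b$. The groups $K^M_n(L)$ and $K_n(L)$ have no $p$-torsion.
\item The map $K_n^M(L)/p\to K_n(L)/p$ is an isomorphism, and $d\log$ embeds this group in $\Omega^n_L$.
\item On smooth $L$-schemes, $\Z/p^r(b)\cong W_r\Omega^b_{\log}[-b]$ for the Zariski and the \'etale topology.
\end{enumerate}
\end{thm}

For a central simple $F$-algebra $B$, let $\tr:K_n(B)\to K_n(F)$ be given by restriction of scalars.

\begin{prop}\label{prop:Nrd}
Suppose that $B$ has degree $d=p^r$. Then there is a unique homomorphism $\Nrd:K_n(B)\to K_n(F)$ with $d\cdot\Nrd=\tr$. It commutes with field extensions and with transfers for finite field extensions, and is the Morita isomorphism if $B$ is split. Its kernel is the $p$-primary torsion subgroup of $K_n(B)$.
\end{prop}

\begin{proof}
Let $L$ be a finite separable splitting field. Over $L$, the map $\tr$ is $d$ times the Morita isomorphism. Thus for $z\in K_n(B)$, the element $\tr(z)$ becomes divisible by $d$ in $K_n(L)$. As $\Omega^n_F\to\Omega^n_L$ is injective, so is $K_n(F)/p\to K_n(L)/p$. Since $K_n(L)$ has no $p$-torsion, it follows by induction that $\tr(z)$ is divisible in $K_n(F)$ by $p,p^2,\ldots,p^r$. The absence of $p$-torsion in $K_n(F)$ gives the uniqueness, the additivity and the compatibilities.

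The two compositions of $\tr$ with $K_n(F)\to K_n(B)$ are multiplication by $d^2$, since the bimodule $B\otimes_FB$ is isomorphic to $B^{d^2}$ (compare \cite{GHR}). Hence $\ker\Nrd$ is killed by $d^2$. Conversely, $\Nrd$ kills all $p$-primary torsion, since its target has none.
\end{proof}

\section{An example}\label{sec:Example}

The reduced norm of proposition~\ref{prop:Nrd} is not always injective. Let $k$ be a local field of characteristic $p$, and let $k_1,k_2$ be distinct cyclic extensions of degree $p$. Over $F=k((x))((y))$, consider the product of cyclic algebras
\[
B=(k_1/k,x)\otimes(k_2/k,y).
\]
By a theorem of Platonov \cite{Platonov},
\[
SK_1(B)\cong \Br(k_1k_2/k)/\bigl(\Br(k_1/k)+\Br(k_2/k)\bigr),
\]
and by local class field theory this is $\Z/p$. Let $F'=F(t_2,\ldots,t_n)$. The product with $\{t_2,\ldots,t_n\}$ maps $K_1(B)$ to $K_n(B_{F'})$, and the iterated residue is a left inverse up to sign. Thus $K_n(B_{F'})$ has $p$-torsion, and the hypothesis on the degree in theorem~\ref{IntroThm:Main} is needed for each $n\ge1$.

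\section{The \v Cech scheme}\label{sec:Cech}

We now fix $A$ and $X$ as in theorem~\ref{IntroThm:Main}, so $\dim X=p-1$. In sections~\ref{sec:Cech}--\ref{sec:MotCoh}, all spectra and all coefficients are localized at $p$. In particular, $H^{*,*}(L)$ is torsion-free for every field $L\supset F$, by theorem~\ref{thm:GL}(1).

Let $\sX$ be the simplicial scheme $m\mapsto X^{m+1}$, and define $\tX$ by the cofiber sequence
\begin{equation}\label{eqn:Cofiber}
\sX_+\to\Spec F_+\to\tX.
\end{equation}
If a smooth $F$-scheme $Y$ admits a morphism to $X$, then $\sX\times Y\to Y$ is a weak equivalence, and so $\tX\wedge Y_+$ is contractible.

It is convenient to grade cohomology by the difference of the two indices. For a motivic spectrum $E$ we write
\[
E^{[s]}(-):=\bigoplus_bE^{b+s,b}(-),
\]
and we set $\Gamma^s:=H^{[s]}(\sX)$. Note that
\begin{equation}\label{eqn:Dim}
H^{[s]}(X)=0\quad\text{for }s\ge p.
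\end{equation}

\begin{lem}\label{lem:Low}
1. The map $H^{[s]}(F)\to\Gamma^s$ is an isomorphism for $s\le1$. In particular $\Gamma^1=0$.\\
2. For each $b$ there is an exact sequence
\[
0\to H^{b+2,b}(\sX)\to H^{b+2}_\et(F,\Z_{(p)}(b))\to H^{b+2}_\et(F(X),\Z_{(p)}(b)).
\]
\end{lem}

\begin{proof}
Let $\epsilon$ be the map from the \'etale to the Zariski site, and let $C$ be the cone of $\Z_{(p)}(b)\to R\epsilon_*\epsilon^*\Z_{(p)}(b)$. Zariski and \'etale motivic cohomology agree rationally, so $C[1]$ is the analogous cone for $\Q_p/\Z_p(b)$. By theorem~\ref{thm:GL}(3), $C$ is therefore concentrated in degrees $\ge b+2$, and
\[
\mathcal H^{b+2}(C)=\varinjlim_rR^1\epsilon_*W_r\Omega^b_{\log}.
\]
Sections of this sheaf over $X$ inject into the generic stalk \cite{GrosSuwa, CHK}, which is $H^{b+2}_\et(F(X),\Z_{(p)}(b))$. Since $X$ has a point over a separable extension of $F$, the map $\sX\to\Spec F$ induces an isomorphism on \'etale hypercohomology. Both assertions follow by taking hypercohomology on $\sX$ and on $\Spec F$.
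\end{proof}

For $b=1$ we get $H^{3,1}(\sX)=\ker(\Br(F)\to\Br(F(X)))$, which is cyclic of order $p$ and generated by $[A]$. We denote this generator by $\mu\in\Gamma^2$.

By lemma~\ref{lem:Low}(1) and the vanishing of $H^{[s]}(F)$ for $s\ge1$, the boundary map for \eqref{eqn:Cofiber} gives an isomorphism
\begin{equation}\label{eqn:Reduced}
\Gamma^+:=\bigoplus_{s\ge1}\Gamma^s\xrightarrow{\ \sim\ }H^{*,*}(\tX).
\end{equation}

\section{Slices and a Milnor operation}

Let $\KGL$ be the $K$-theory spectrum, $\beta$ the Bott element, and $\kgl=f_0\KGL$ the effective cover. By Levine's computation of the slices \cite[theorems 6.4.2, 9.0.3 and 10.5.1]{LevineHC}, the triangle $f_1\KGL\to f_0\KGL\to s_0\KGL$ takes the form
\begin{equation}\label{eqn:Slice}
\Sigma^{2,1}\kgl\xrightarrow{\beta}\kgl\xrightarrow{\rho}H\Z\xrightarrow{\partial}\Sigma^{3,1}\kgl.
\end{equation}
Here $\rho$ is a ring map and \eqref{eqn:Slice} is a triangle of $\kgl$-modules \cite{GRSO}. The orientation of $\KGL$ lifts to $\kgl$, since algebraic cobordism is effective. We also have
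\begin{equation}\label{eqn:Conn}
\kgl^{[s]}(F)=0\quad\text{for }s\ge1.
\end{equation}
Indeed, for $b\le0$ we have $\kgl^{a,b}(F)=K_{2b-a}(F)_{(p)}$. For $b>0$, the group $\kgl^{a,b}(F)$ is $\pi_{2b-a}$ of the $b$th stage of the homotopy coniveau tower. This is a simplicial spectrum with connective terms, which is trivial in simplicial degrees $<b$.

Let $g$ be a positive integer generating $(\Z/p)^\times$. There is a ring endomorphism $\psi$ of $\KGL$ with $\psi(\beta)=g\beta$, the Adams operation. One obtains it from the $g$th power map of $B\G_m$ and the description $\KGL=\Sigma^\infty B\G_{m+}[\beta^{-1}]$ of \cite{GepSn}. By the functoriality of the slice tower, $\psi$ acts on \eqref{eqn:Slice}. It preserves the unit, and so acts as the identity on $H\Z$, the zeroth slice of the sphere spectrum. Thus
\begin{equation}\label{eqn:Adams}
\psi\beta=g\beta\psi,\qquad \rho\psi=\rho,\qquad g\psi\partial=\partial.
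\end{equation}

\begin{lem}\label{lem:Free}
The groups $V:=\kgl^{*,*}(\tX)$ and $H^{*,*}(\tX)$ are killed by $p$. On $V$ we have
\[
\ker\beta=\im\beta^{p-2},\qquad \im\beta=\ker\beta^{p-2}.
\]
\end{lem}

\begin{proof}
Let $E$ be an oriented ring spectrum and $Y$ a smooth projective $F$-scheme. By the Pontryagin--Thom construction \cite[theorem 2.11]{Voev03}, multiplication by the class $[Y]\in E^{*,*}(F)$ on $E^{*,*}(\tX)$ factors through $E^{*,*}(\tX\wedge Y_+)$. It is therefore zero if $Y$ maps to $X$.

A separable maximal subfield of $A$ has class $p$, which gives the first assertion. The class $[X]\in\kgl^{2-2p,1-p}(F)=\Z_{(p)}\beta^{p-1}$ may be computed over a splitting field, where it is $[\P^{p-1}]=\pm\beta^{p-1}$. Hence $\beta^{p-1}V=0$.

By \eqref{eqn:Adams} we have $(\psi-1)V\subset\ker\rho=\beta V$, and so $(\psi-g^i)\beta^iV\subset\beta^{i+1}V$. Thus $\prod_{i=0}^{p-2}(\psi-g^i)$ kills $V$. The $g^i$ are distinct modulo $p$, so
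\[
V=V_0\oplus\ldots\oplus V_{p-2},
\]
with $\psi=g^i$ on $V_i$. The map $\beta$ raises the index $i$ by one, modulo $p-1$.

Again by \eqref{eqn:Adams}, $\im\beta=\ker\rho$ contains $V_i$ for $i\neq0$, and $\ker\beta=\im\partial$ is contained in $V_{p-2}$. Therefore $\beta:V_i\to V_{i+1}$ is bijective for $0\le i<p-2$, while $\beta V_{p-2}=\beta^{p-1}V_0=0$. It follows that
\[
\ker\beta=V_{p-2}=\im\beta^{p-2},\qquad \im\beta=\bigoplus_{i\ne0}V_i=\ker\beta^{p-2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:Q}
There is an endomorphism $Q$ of $\Gamma^+$ of bidegree $(2p-1,p-1)$, so that $Q(\Gamma^s)\subset\Gamma^{s+p}$, with the following properties:
\begin{enumerate}
\item $\ker Q=\im Q$.
\item If $c\in\im Q$ and $x\in\Gamma^+$ are homogeneous, then $Q(cx)=\pm c\,Q(x)$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $x\in H^{*,*}(\tX)$. As $\partial x\in\ker\beta$, we may write $\partial x=\beta^{p-2}z$ by lemma~\ref{lem:Free}. The element $z$ is unique modulo $\ker\beta^{p-2}=\im\beta=\ker\rho$, so we can set
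\[
Q(x):=\rho(z).
\]
Now $Q(x)=0$ if and only if $z\in\ker\beta^{p-2}$, that is, if and only if $\partial x=0$. Thus $\ker Q=\im\rho$. For any $z\in V$, the element $\beta^{p-2}z$ lies in $\ker\beta=\im\partial$, so $\im Q=\im\rho$ as well. We transport $Q$ to $\Gamma^+$ by \eqref{eqn:Reduced}; this gives (1).

By \eqref{eqn:Conn}, the boundary map $\kgl^{[s]}(\sX)\to\kgl^{[s+1]}(\tX)$ is bijective for $s\ge1$. Up to sign, $Q$ is therefore given on $\Gamma^+$ by the same rule, with $z\in\kgl^{*,*}(\sX)$. In particular, $c=\rho(\tilde c)$ for some $\tilde c\in\kgl^{*,*}(\sX)$. As $\partial$ is $\kgl$-linear,
\[
\partial(cx)=\pm\tilde c\,\partial x=\pm\beta^{p-2}\tilde cz,
\]
and $\rho(\tilde cz)=c\rho(z)$. This proves (2).
\end{proof}

\section{Periodicity}\label{sec:Period}

The construction in this section is that of Voevodsky \cite{Voev11}. We go through it to make clear that it is valid over $F$.

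Let $\DM$ be the stable $\infty$-category of $H\Z_{(p)}$-modules in $\SH(F)$, let $M(Y)\in\DM$ be the motive of $Y$, and put $T:=M(\sX)$. Let $\DM_X$ be the localizing subcategory generated by the Tate twists of the $M(Y)$, where $Y$ is smooth and admits a morphism to $X$. This is a tensor category with unit $T$. Since $\tX$ pulls back to zero over each such $Y$, we have
\[
\Hom(P,T(b)[a])=\Hom(P,\Z_{(p)}(b)[a])=:H^{a,b}(P)\quad\text{for }P\in\DM_X.
\]
In particular, $H^{*,*}(\sX)$ is the graded endomorphism ring of $T$. An object $P$ of $\DM_X$ which pulls back to zero over $X$ is itself zero, since then $P\otimes M(X^{m+1})=0$ for all $m\geq0$, and so $P=P\otimes T=0$.

Define $M$ by the distinguished triangle
\[
T(1)[2]\xrightarrow{\iota}M\xrightarrow{e}T\xrightarrow{\mu}T(1)[3].
\]
For $0\le i\le p-1$, the symmetric power $S^i$ of $M$ in $\DM_X$ is a summand of $M^{\otimes i}$, as $i!$ is invertible. We view $M$ as a filtered object with $\Fil^1M=T(1)[2]$. Permutations act trivially on the tensor powers of $T(1)[2]$, so $S^i$ inherits a decreasing filtration with
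\[
\gr^jS^i=T(j)[2j],\qquad 0\le j\le i.
\]

Take $1\le i\le p-1$. The map $\id\otimes e$ induces a filtered map $S^i\to S^{i-1}$, which for $j<i$ is multiplication by the unit $(i-j)/i$ on $\gr^j$. The map $\iota\otimes\id$ induces a map $S^{i-1}(1)[2]\to S^i$, which raises the filtration by one and is the identity on graded pieces. We thus have isomorphisms of filtered objects
\begin{equation}\label{eqn:Sym}
S^i/\Fil^iS^i\cong S^{i-1},\qquad \Fil^1S^i\cong S^{i-1}(1)[2].
\end{equation}
Iterating, we find $\Fil^jS^i/\Fil^{j+2}S^i\cong M(j)[2j]$ for $j<i$. Hence each attaching map $\gr^jS^i\to\gr^{j+1}S^i[1]$ is a unit multiple of $\mu$.

\begin{lem}\label{lem:Motive}
There is an isomorphism $M(X)\cong S^{p-1}$. Over a splitting field $L$, its components $M(X_L)\to\Z_{(p)}(j)[2j]$ are unit multiples of the powers $h^j$ of the hyperplane class.
\end{lem}

\begin{proof}
We have $\Z(1)=\G_m[-1]$, and $\mu$ is the class of the $\G_m$-gerbe of $A$. The tautological twisted line bundle trivializes this gerbe on $X$. It therefore gives a null-homotopy of $\mu|_X$, that is, a lifting $\lambda:M(X)\to M$ of $M(X)\to T$. Consider the composition
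\[
M(X)\xrightarrow{\text{diag}}M(X)^{\otimes p-1}\xrightarrow{\lambda^{\otimes p-1}}M^{\otimes p-1}\to S^{p-1}.
\]
We pull back along $X\to\Spec F$. Over the base $X$, the object $T$ is the unit, and the same null-homotopy splits $M$ as $T\oplus T(1)[2]$. The variety $X$ becomes the projective bundle $X\times X\to X$. The map $\lambda$ becomes $(1,\eta)$, where $\eta$ is the difference of the two trivializations of the gerbe on $X\times X$, namely $\eta=\pm c_1(\sO(-1,1))$.

Our map now has components $\binom{p-1}{j}\eta^j$, $0\le j\le p-1$. The binomial coefficients are prime to $p$, so it is an isomorphism over $X$ by the projective bundle formula. Hence it is an isomorphism in $\DM_X$. Restricting to an $L$-point of the base gives the last assertion.
\end{proof}

\begin{prop}\label{prop:Period}
There is a class $\gamma\in H^{2p+2,p}(\sX)$ such that the product with $\gamma$, $\Gamma^s\to\Gamma^{s+p+2}$, is surjective for $s\ge0$ and bijective for $s\ge1$.
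\end{prop}

\begin{proof}
Let $D=S^{p-2}$. Lemma~\ref{lem:Motive} and \eqref{eqn:Sym} give distinguished triangles
\begin{align*}
&T(p-1)[2p-2]\to M(X)\to D\xrightarrow{\delta_1}T(p-1)[2p-1],\\
&D(1)[2]\to M(X)\to T\xrightarrow{\delta_2}D(1)[3].
\end{align*}
Put $\gamma=\delta_1(1)[3]\circ\delta_2$. We have the exact sequences
\begin{align*}
&H^{[s+p-1]}(X)\to\Gamma^s\xrightarrow{\delta_1^*}H^{[s+p]}(D)\to H^{[s+p]}(X),\\
&H^{[s+p+1]}(X)\to H^{[s+p]}(D)\xrightarrow{\delta_2^*}\Gamma^{s+p+2}\to H^{[s+p+2]}(X),
\end{align*}
and we conclude by \eqref{eqn:Dim}.
\end{proof}

We can now play the operation $Q$, of degree $p$, against the periodicity, of degree $p+2$.

\begin{thm}\label{thm:Vanish}
$\Gamma^s=0$ for $3\le s\le p+1$.
\end{thm}

\begin{proof}
Since $\Gamma^+$ vanishes in degrees $\le1$, proposition~\ref{prop:Q}(1) shows that
\begin{equation}\label{eqn:Inj}
Q\text{ is injective on }\Gamma^s\text{ for }1\le s\le p+1.
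\end{equation}
In particular, $Q(\mu)$ is a non-zero element of $H^{2p+2,p}(\sX)$. This group is killed by $p$, and by proposition~\ref{prop:Period} it is generated by $\gamma$. Thus $\gamma\in\im Q$.

Now let $x\in\Gamma^s$ be homogeneous, with $3\le s\le p+1$. By proposition~\ref{prop:Period} we can write $Q(x)=\gamma y$ with $y\in\Gamma^{s-2}$. By proposition~\ref{prop:Q},
\[
0=Q(Q(x))=\pm\gamma\,Q(y).
\]
The product with $\gamma$ is injective on $\Gamma^+$, so $Q(y)=0$. Applying \eqref{eqn:Inj} twice, we get $y=0$ and then $x=0$.
\end{proof}

\section{Motivic cohomology of the Severi--Brauer variety}\label{sec:MotCoh}

The line bundle $\sO(p)$ is defined over $F$, so the hyperplane class $h$ makes sense in $H^{2,1}(X)_\Q$. By Galois descent and the projective bundle formula,
\[
H^{*,*}(X)_\Q=H^{*,*}(F)_\Q[h]/(h^p).
\]
Let $N^{a,b}\subset H^{a,b}(F)$ be the subgroup generated by the transfers from the finite splitting fields of $A$. It contains $pH^{a,b}(F)$, so $N^{a,b}=H^{a,b}(F)$ for $a\neq b$.

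\begin{thm}\label{thm:MotCoh}
1. For each $n$, the sequence
\[
0\to N^{n,n}\to H^{n,n}(F)\xrightarrow{\mu}H^{n+3,n+1}(\sX)\to0
\]
is exact.\\
2. $H^{*,*}(X)$ is torsion-free. As a subgroup of $H^{*,*}(X)_\Q$, it is
\[
H^{*,*}(F)\oplus N^{*,*}h\oplus\ldots\oplus N^{*,*}h^{p-1}.
\]
\end{thm}

\begin{proof}
The filtration on $S^{p-1}\cong M(X)$ gives a spectral sequence with finitely many columns,
\[
E_1^{j,t}=\Gamma^t\Longrightarrow H^{[j+t]}(X),\qquad 0\le j\le p-1,
\]
with differentials $d_r:E_r^{j,t}\to E_r^{j-r,t+r+1}$. For $j\ge1$, the map $d_1$ is the product with a unit multiple of $\mu$. By lemma~\ref{lem:Low} and theorem~\ref{thm:Vanish}, the only non-zero terms with $j+t\le p+1$ have $t\le0$ or $t=2$.

Consider the term $E_1^{p-2,2}$. It does not survive, by \eqref{eqn:Dim}. The differentials leaving it have targets with $t\ge4$ and $j+t=p+1$, so they are zero. The only differential arriving at it is $d_1:E_1^{p-1,0}\to E_1^{p-2,2}$. Therefore $\mu:\Gamma^0\to\Gamma^2$ is surjective. It follows that $E_2^{j,2}=0$ for all $j\le p-2$.

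Next, let $L$ be a finite separable splitting field. The spectral sequence for $X_L$ degenerates at $E_1$. The map $H^{*,*}(F)\to H^{*,*}(L)$ is injective, since its kernel is torsion. By induction on $r$, no term with $t\le0$ receives a non-zero differential.

Thus $H^{*,*}(X)$ has an increasing filtration indexed by $0\le j\le p-1$. Its graded piece is $H^{*,*}(F)$ for $j=0$, and for each $j\ge1$ it is
\[
I:=\ker\bigl(\mu:H^{[0]}(F)\to\Gamma^2\bigr)\oplus\bigoplus_{t<0}H^{[t]}(F).
\]
In particular, $H^{*,*}(X)$ is torsion-free. By lemma~\ref{lem:Motive}, the filtration is the one by the degree in $h$. For $j\ge1$, the group $I$ is exactly the group of coefficients of $h^j$ in elements of degree $\le j$.

It remains to identify $I$. If $L'$ is any finite splitting field and $z\in H^{*,*}(L')$, the transfer of $zh^j$ from $X_{L'}$ to $X$ is $N_{L'/F}(z)h^j$, by the projection formula. Hence $N^{*,*}h^j\subset H^{*,*}(X)$, and $N^{*,*}\subset I$.

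For the other inclusion we need only consider $z\in I\cap H^{n,n}(F)$. Such a $z$ is the coefficient of $h^{p-1}$ in some class $w\in H^{2p-2+n,p-1+n}(X)$, so it is the push-forward of $w$ to $\Spec F$. But $w$ is a sum of classes coming from closed points $x$ of $X$, and each $F(x)$ splits $A$. Thus $z\in N^{n,n}$.

We have shown that $I=N^{*,*}$, which proves (1). Assertion (2) follows by induction on the degree in $h$.
\end{proof}

\section{$K$-theory}\label{sec:K}

For $Y$ smooth over $F$, the slice tower gives a spectral sequence from the groups $H^{2b-n,b}(Y)$ to $K_n(Y)$ \cite{FS, LevineHC}. The resulting filtration $\Fil^bK_n(Y)$ is finite. The spectral sequence degenerates rationally, and the Chern character identifies $\Fil^bK_n(Y)_\Q$ with $\bigoplus_{c\ge b}H^{2c-n,c}(Y)_\Q$, compatibly with products (see \cite{Riou}). For a field, the last step $H^{n,n}\to K_n$ is the usual map from Milnor $K$-theory, which commutes with transfers.

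Suppose that $H^{*,*}(Y)_{(p)}$ is torsion-free. Then all differentials vanish after localizing at $p$. Hence $K_n(Y)_{(p)}$ is torsion-free, its graded pieces are the groups $H^{2b-n,b}(Y)_{(p)}$, and its filtration is induced from that of $K_n(Y)_\Q$. This applies to $Y=\Spec F$ and, by theorem~\ref{thm:MotCoh}, to $Y=X$.

Let $\xi\in K_0(X)_\Q$ be the class of $\sO(-1)$, so that
\[
K_n(X)_\Q=K_n(F)_\Q[\xi]/(1-\xi)^p.
\]
Let $\sN_n\subset K_n(F)$ be the subgroup generated by the transfers from the finite splitting fields of $A$. It contains $pK_n(F)$.

\begin{prop}\label{prop:KX}
As a subgroup of $K_n(X)_\Q$,
\[
K_n(X)_{(p)}=K_n(F)_{(p)}\oplus\bigoplus_{j=1}^{p-1}(\sN_n)_{(p)}\cdot(1-\xi)^j.
\]
\end{prop}

\begin{proof}
We localize at $p$ throughout. The right-hand side is contained in the left by the projection formula. As the filtration is finite, it suffices to show that each class in $H^{2b-n,b}(X)$ lifts to an element of $\Fil^bK_n(X)$ lying in the right-hand side. This is clear for classes coming from $F$. By theorem~\ref{thm:MotCoh}, we are left with the classes $\bar zh^j$, where $j\ge1$, $c=b-j$ and $\bar z\in N^{2c-n,c}$.

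The class $\bar z$ lifts to some $z\in\sN_n\cap\Fil^cK_n(F)$. Indeed, if $c=n$, then $\bar z$ is a sum of norms of symbols from splitting fields. If $c\ne n$, then $\bar z$ is divisible by $p$, and so lifts to $p\Fil^cK_n(F)$. The element $z(1-\xi)^j$ lies in $\Fil^bK_n(X)$ and has class $\bar zh^j$, as one sees from the Chern character.
\end{proof}

\begin{proof}[Proof of theorem~\ref{IntroThm:Main}]
By Quillen \cite[\S8, theorem 4.1]{Quillen}, we have
\[
K_n(X)\cong\bigoplus_{i=0}^{p-1}K_n(A^{\otimes i}).
\]
Thus $K_n(A)$ has no $p$-torsion, and $\Nrd$ is injective by proposition~\ref{prop:Nrd}.

Extending scalars to a splitting field, we see that the map $K_n(A)\to K_n(X)_\Q$ sends $z$ to $\Nrd(z)\xi$. By proposition~\ref{prop:KX}, $\Nrd(z)$ lies in $(\sN_n)_{(p)}$. As $K_n(F)/\sN_n$ is killed by $p$, it lies in $\sN_n$. Conversely, $\Nrd$ commutes with transfers and is bijective over splitting fields. It therefore maps the subgroup of $K_n(A)$ generated by the transfers from splitting fields onto $\sN_n$. Hence this subgroup is all of $K_n(A)$, and $\Nrd(K_n(A))=\sN_n$.

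Applying theorem~\ref{thm:GL}(2) to $F$ and to its finite extensions, we have
\[
K_n(F)/\sN_n=K_n^M(F)_{(p)}/N^{n,n}.
\]
By theorem~\ref{thm:MotCoh}(1) and lemma~\ref{lem:Low}(2), the product with $[A]$ identifies this group with the kernel of
\[
H^{n+3}_\et(F,\Z_{(p)}(n+1))\to H^{n+3}_\et(F(X),\Z_{(p)}(n+1)).
\]
In particular, this kernel is killed by $p$. For any field $L\supset F$, the proof of lemma~\ref{lem:Low} gives $H^{n+2}_\et(L,\Z_{(p)}(n+1))=0$. The $p$-torsion of $H^{n+3}_\et(L,\Z_{(p)}(n+1))$ is thus $H^{n+2}_\et(L,\Z/p(n+1))=H^{n+2}_p(L)$. This gives the exactness at the two remaining places.
\end{proof}

\begin{cor}\label{cor:Torsion}
Let $B$ be a central simple $F$-algebra of index $p^rm$, with $r\ge1$ and $p\nmid m$. Then for all $n$, the $p$-primary torsion of $K_n(B)$ is killed by $p^{r-1}$.
\end{cor}

\begin{proof}
Take a separable splitting field $L$ of degree $p^rm$, and let $F'$ be the fixed field of a Sylow $p$-subgroup in its Galois closure. Some factor of $L\otimes_FF'$ has degree dividing $p^r$ over $F'$, and it is reached from $F'$ by a tower of extensions of degree $p$. Hence $B$ acquires index dividing $p$ over an extension $F''$ of $F'$ of degree dividing $p^{r-1}$. By theorems~\ref{IntroThm:Main} and \ref{thm:GL} and Morita invariance, $K_n(B_{F''})$ has no $p$-torsion. Now apply the transfer from $F''$ to $F$.
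\end{proof}

For $r=2$ and $n\ge1$, the example of section~\ref{sec:Example} shows that this bound is attained.

\begin{proof}[Proof of theorem~\ref{IntroThm:SK2}]
The group $SK_2(A)$ is killed by the index of $A$, since it dies over each splitting field. Let $\ell$ be a prime dividing the index. If $\ell$ is the characteristic, then $K_2(A)$ has no $\ell$-torsion, by corollary~\ref{cor:Torsion}. Otherwise, choose a finite extension $L$ of degree prime to $\ell$ over which $A$ has index $\ell$. The $\ell$-primary part of $SK_2(A)$ injects into $SK_2(A_L)$, which is zero by theorem~\ref{IntroThm:KL}.
\end{proof}

Finally, $H^{n+2}_p(F)$ is a quotient of $\Omega^{n+1}_F$, which vanishes if $[F:F^p]\le p^n$. Theorem~\ref{IntroThm:Main} thus gives

\begin{cor}
Let $A$ be a central division algebra of degree $p$ over $F$, and suppose that $[F:F^p]=p^d$. Then $\Nrd:K_n(A)\to K_n(F)$ is an isomorphism for all $n\ge d$.
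\end{cor}

\end{document}
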